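\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\QQbar}{\overline{\bbQ}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\hgt}{\operatorname{ht}}
\numberwithin{equation}{section}

\title[Uniformly bounded portraits]{Uniformly bounded portraits in families of cubic polynomials and quadratic maps}
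\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove unconditional uniform bounds for rational preperiodic points, over every number field, in a two-parameter family that dominates the moduli space of cubic polynomials and has Zariski dense rational parameters. We prove the same for explicit rational curves sweeping out the moduli space of rational maps of any degree, including degree two, and for families of codimension one among polynomials of higher degree. We also prove a conjecture of Canci and Vishkautsan on quadratic maps with a critical $2$-cycle.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K$ be a number field, let $f\in K(z)$ have degree at least $2$, and write $f^n$ for the $n$th iterate of $f$. A point $x$ is {\bf periodic} if $f^n(x)=x$ for some $n\ge1$, and {\bf preperiodic} if its forward orbit is finite. The {\bf preperiod} of a preperiodic point is the number of steps it takes to reach a periodic point. The preperiodic points in $\bbP^1(K)$, with an arrow from each point to its image, form the {\bf portrait} $G(f,K)$. This graph is finite by Northcott's theorem \cite{northcott}, and $\#G(f,K)$ denotes its number of vertices.

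\subsection{Uniform boundedness in families}
The central problem about portraits is the following analogue of Merel's theorem \cite{merel} on torsion points of elliptic curves.

\begin{conj}[Morton--Silverman \cite{morton/silverman}]\label{conj:MS}
The number $\#G(f,K)$ is bounded in terms of $\deg f$ and $[K:\bbQ]$.
\end{conj}

For the polynomials $z^2+c$, Poonen \cite{poonen:1998} listed the portraits over $\bbQ$ on the assumption that there are no long rational cycles. Doyle and Krumm \cite{doyle/krumm} found all the portraits that occur infinitely often over quadratic fields. Using \cite{doyle/poonen}, they also showed that only finitely many portraits occur infinitely often over fields of any given degree. Results of this kind treat one dynamical modular curve at a time, so they leave open the possibility of infinitely many portraits, each occurring finitely often. It is this possibility that we want to exclude.

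We call a family $(f_P)$ of maps parametrized by a variety $V$ {\bf uniformly bounded over $K$} if $\#G(f_P,K)$ is bounded as $P$ ranges over $V(K)$. This is of interest when $V$ has many rational points and the number of primes of bad reduction of $f_P$ is unbounded, since bounds in terms of the bad primes are known \cite{morton/silverman,benedetto}.

\subsection{Earlier results}
Looper \cite{looper:2021,looper:poly} proved uniform boundedness for polynomials over a fixed number field, assuming generalizations of the $abc$ conjecture. Unconditional results are scarce. Latt\`es families are covered by Merel's theorem. Ingram \cite{ingram} obtained one-parameter examples by pulling back weighted homogeneous families of polynomials along suitably generic maps of the parameter line, and Pasten \cite{pasten} gave further families of polynomials. Recently Zhang \cite{zhang} proved that $z^d+c$ is uniformly bounded over every number field if $d\ge4$, and over number fields not containing $\sqrt{-3}$ if $d=3$. This suggests the following question.

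\begin{ques}\label{ques:intro}
Can a family with Zariski dense rational parameters dominate a moduli space of dimension greater than one, and be proved uniformly bounded over every number field? What can be proved over every number field in degrees $2$ and $3$?
\end{ques}

\subsection{Main results}
We answer the first part of Question~\ref{ques:intro} for the moduli space of cubic polynomials.

\begin{thm}\label{thm:main}
Let $V$ be the surface defined by $\alpha^3+\beta^3=9$ and $\alpha\beta t\ne0$. To a point $(\alpha,\beta,t)$ of $V$ attach the polynomial
\[
f(z)=t^3z(z-\alpha^3)(z+\beta^3).
\]
\begin{enumerate}[(a)]
\item This family is uniformly bounded over every number field.
\item The set $V(\bbQ)$ is Zariski dense in $V$.
\item Every cubic polynomial over $\QQbar$ with three distinct finite fixed points is conjugate over $\QQbar$ to a member of the family.
\end{enumerate}
\end{thm}

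We know of no earlier family that answers this part of the question. No single completion can account for (a), because the family has cycles of every length over $\bbR$ and over each $\bbQ_p$; see Remark~\ref{rem:local}.

Theorem~\ref{thm:main} comes from a bound that ignores certain primes of bad reduction altogether. We normalize each finite place $v$ of $K$ by $v(K^*)=\bbZ$. For a finite set $S$ of finite places and an integer $m\ge2$, put
\[
U(S,m):=\{x\in K^*: m\text{ divides }v(x)\text{ for all }v\notin S\}.
\]

\begin{thm}\label{thm:cubic}
There is a constant $B=B(K,S)$ such that $\#G(f,K)\le B$ for every polynomial $f(z)=az(z-r)(z-s)$ with $a,\ r,\ s,\ r-s\in U(S,3)$.
\end{thm}

Our next result concerns rational maps of any degree. Over $\QQbar$, every map that has a $2$-cycle with nonzero multiplier is conjugate to a map $g$ as in the following statement.

\begin{thm}\label{thm:rational}
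Let $g\in K(z)$ have degree $d\ge2$, a simple pole at $0$, and a simple zero at $\infty$. Let $m\ge2$ be prime to the multiplicity of each zero and each pole of $g$. There is a constant $B=B(K,S,g,m)$ such that
\[
\#G(tg,K)\le B\qquad\text{for all }t\in U(S,m).
\]
In particular, if all zeros and poles of $g$ are simple, then the family $t^2g(z)$ is uniformly bounded over every number field containing $K$.
\end{thm}

The family $t^2g$ is the orbit of $g$ under postcomposition with the diagonal torus of $\operatorname{SL}_2$, and such an orbit passes through the general point of the moduli space of degree-$d$ maps. For $d=2$, that space is a plane, and it is the union of the parallel lines $\Per_2(\lambda)$ on which the $2$-cycle has multiplier $\lambda$ \cite{milnor}. If $\lambda\ne0,1$, we may move the cycle to $\{0,\infty\}$ and the remaining pole to $1$; the remaining zero is then $1/\lambda$. Theorem~\ref{thm:rational} therefore has the following consequence.

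\begin{cor}\label{cor:quadratic}
For each $\lambda\in\QQbar\smallsetminus\{0,1\}$, the family of quadratic maps
\[
f_t(z)=t^2\,\frac{\lambda z-1}{z^2-z},\qquad t\ne0,
\]
which covers the line $\Per_2(\lambda)$, is uniformly bounded over every number field containing $\lambda$.
\end{cor}

For polynomials of higher degree we come within one dimension of the whole moduli space.

\begin{thm}\label{thm:higher}
Let $d\ge4$ and $\lambda\in\QQbar^*$. There is a family of polynomials of degree $d$, parametrized by a variety $V$ of dimension $d-2$ over $\bbQ(\lambda)$, with the following properties.
\begin{enumerate}[(a)]
\item The family is uniformly bounded over every number field containing $\lambda$.
\item For some number field $K$, the set $V(K)$ is Zariski dense in $V$.
\item Every polynomial of degree $d$ over $\QQbar$ with a fixed point of multiplier $\lambda$ is conjugate over $\QQbar$ to a member of the family.
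\end{enumerate}
\end{thm}

These theorems fall short of Conjecture~\ref{conj:MS} in two ways. The bounds depend on $K$ and not only on its degree. Also, a map defined over $K$ will usually enter our families only over an extension of $K$ that depends on the map. In particular, we do not settle the conjecture for all cubic polynomials, or for $z^2+c$.

\subsection{Quadratic maps with a critical $2$-cycle}
Corollary~\ref{cor:quadratic} omits the line $\Per_2(0)$. Canci and Vishkautsan \cite{canci/vishkautsan} carried out Poonen's program on this line. They excluded rational cycles of lengths $3$ through $6$, conjectured that no longer ones exist \cite[Conj.~1]{canci/vishkautsan}, and showed that their conjecture leaves $13$ portraits over $\bbQ$, each with at most $9$ vertices. A short argument over the real numbers proves that conjecture.

\begin{thm}\label{thm:critical}
Let $K$ be a number field with a real embedding, and let $f\in K(z)$ be a quadratic map with a $K$-rational critical point of exact period $2$.
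\begin{enumerate}[(a)]
\item The map $f$ has no $K$-rational cycle of length greater than $2$. In particular, the classification in \cite{canci/vishkautsan} holds unconditionally.
\item The number $\#G(f,K)$ is bounded in terms of $[K:\bbQ]$ alone.
\end{enumerate}
\end{thm}

Part (b) gives Conjecture~\ref{conj:MS} for these maps over all fields of odd degree. It relies on a recent preprint of Ji and Xie \cite{ji/xie}, which we use nowhere else.

\subsection{Outline of the paper}
Section~\ref{sec:curves} turns divisibility of valuations into finiteness statements. The descent used there is that of Darmon and Granville \cite{darmon/granville}. The idea of applying such a descent to periodic points comes from Zhang \cite{zhang}, as does the treatment of genus one by a uniform Mordell--Lang theorem on a product of two elliptic curves.

The new part of our argument is the source of the divisibility. Zhang compares two periodic points by means of the rotational symmetry of $z^d+c$, and obtains the exponent $d-1$. We compare one preperiodic point with the preimages of a marked cycle. This needs no symmetry and no information on critical orbits, and it survives the degenerations that occur in families with several parameters. The only obstruction comes from cycles that lie close to the marked cycle at some place, and we study these in Section~\ref{sec:cycles}. Polynomials are treated in Section~\ref{sec:polynomials}, rational maps in Section~\ref{sec:rational}, and critical $2$-cycles in Section~\ref{sec:critical}.

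\section{Points with divisible valuations}\label{sec:curves}

Besides Faltings' theorem \cite{faltings}, we need the following special case of R\'emond's quantitative Mordell--Lang theorem.

\begin{thm}[R\'emond \cite{remond}]\label{thm:remond}
Let $A$ be an abelian variety over $\QQbar$ with a symmetric ample line bundle, let $\Gamma\subset A(\QQbar)$ be a finitely generated subgroup, and let $\delta\ge1$. There is a constant $B$ such that $\#(Z\cap\Gamma)\le B$ for every irreducible curve $Z\subset A$ of degree at most $\delta$ that is not a translate of an abelian subvariety.
\end{thm}

Fix $K$, $S$, $m$, and distinct elements $\sigma_1,\dots,\sigma_k\in K$, where $k\ge1$. Set
\begin{align*}
\Sigma&:=\{\sigma_1,\dots,\sigma_k,\infty\},\qquad \chi:=(k+1)(1-1/m)-2,\\
W&:=\{x\in K: x-\sigma_j\in U(S,m)\text{ for }1\le j\le k\}.
\end{align*}
For $z\in\bbP^1(\Kbar)$, let $\epsilon(z)=m$ if $z\in\Sigma$ and $\epsilon(z)=1$ otherwise. We write $\deg_zf$ for the local degree of $f$ at $z$, and we call $f$ {\bf exceptional} if
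\begin{equation}\label{eq:exceptional}
\epsilon(f(z))=\epsilon(z)\deg_zf\qquad\text{for all }z\in\bbP^1(\Kbar).
\end{equation}

\begin{prop}\label{prop:descent}
With this notation, the following hold.
\begin{enumerate}[(a)]
\item If $\chi>0$, then $W$ is finite.
\item If $\chi=0$ and $d\ge2$, then $\#\{x\in W:f(x)\in W\}$ is bounded as $f$ ranges over the maps of degree $d$ in $K(z)$ that are not exceptional.
\end{enumerate}
\end{prop}

\begin{proof}
Let $C$ be the smooth projective model of the curve $y_j^m=z-\sigma_j$, $1\le j\le k$, and let $\pi:C\to\bbP^1$ be the function $z$. By Kummer theory, $C$ is geometrically irreducible and $\pi$ has degree $m^k$. The ramification index of $\pi$ at each point above $z$ is $\epsilon(z)$, so the genus of $C$ satisfies $2g_C-2=m^k\chi$.

The group $U(S,m)/(K^*)^m$ is finite, by the finiteness of the class group and the $S$-unit theorem. The $m$th roots of the elements of $U(S,m)$ thus generate a number field $L$, and $W\subset\pi(C(L))$. Part (a) now follows from Faltings' theorem.

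Suppose that $\chi=0$. We may assume that $C(L)$ is nonempty and regard $C$ as an elliptic curve over $L$. Each $x\in W$ with $f(x)\in W$ is the image of a point of the finitely generated group $C(L)^2$ lying on the curve
\[
Z_f:=\{(P,Q)\in C\times C:\pi(Q)=f(\pi(P))\}.
\]
The two projections $p_1,p_2:Z_f\to C$ are finite, of degrees at most $m^k$ and $dm^k$. Hence the number of geometric components of $Z_f$, and their degrees for the product polarization, are bounded independently of $f$.

Suppose that a component is a translate of an elliptic curve. On that component $p_1$ and $p_2$ are nonconstant maps between curves of genus one, so they are surjective and unramified. Comparing ramification indices in $\pi\circ p_2=f\circ\pi\circ p_1$ gives \eqref{eq:exceptional}. If $f$ is not exceptional, Theorem~\ref{thm:remond} therefore applies to every component of $Z_f$.
\end{proof}

\section{Cycles near an indifferent fixed point}\label{sec:cycles}

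For a finite place $v$ of $K$, let $p$ be its residue characteristic and $Nv$ its norm. We fix an embedding of $\Kbar$ into the completed algebraic closure $\bbC_v$ of $K_v$, and extend $v$ to $\bbC_v$. Let $\calO_v$ be the valuation ring of $\bbC_v$, and let $\calO_v\langle w\rangle$ be the ring of power series over $\calO_v$ whose coefficients tend to $0$. We will use the fact that a series in $\lambda w+w^2\calO_v[[w]]$ with $v(\lambda)=0$ acts as an isometry on the disc $v(w)>0$.

\begin{lem}\label{lem:identity}
Suppose that $v(p)=1$, that $h\in\calO_v\langle w\rangle$, and that all coefficients of $h(w)-w$ have valuation at least $c$, where $c>1/(p-1)$. Then every periodic point of $h$ in $\calO_v$ is fixed.
\end{lem}

\begin{proof}
Under these hypotheses, Poonen's interpolation theorem \cite{poonen:2014}, which extends work of Bell, says that for $x\in\calO_v$ there is a series $H\in\calO_v\langle n\rangle$ with $H(n)=h^n(x)$ for all integers $n\ge0$. If $x$ is periodic, then $H(n)-x$ has infinitely many zeros in $\bbZ_p$. By Strassmann's theorem it vanishes identically.
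\end{proof}

For $\lambda\in K^*$, let $q(\lambda)$ be the order of $\lambda$ if $\lambda$ is a root of unity, and let $q(\lambda)=1$ otherwise. In the next lemma it is essential that the excluded places depend neither on $h$ nor on the period.

\begin{lem}\label{lem:siegel}
Let $\lambda\in K^*$ and $\theta>0$. Let $S(\lambda,\theta)$ be the finite set of places $v$ at which at least one of the conditions
\[
v(\lambda)=0,\qquad v(p)=1,\qquad \theta>\frac1{p-1},\qquad
\theta\log Nv>[K:\bbQ]\,(\hgt(\lambda)+\log2)
\]
fails, where $\hgt$ is the absolute logarithmic height. Let $v\notin S(\lambda,\theta)$ and $h\in\lambda w+w^2\calO_v[[w]]$. If $x\in\bbC_v$ satisfies $v(x)\ge\theta$ and is periodic for $h$, then $h^{q(\lambda)}(x)=x$.
\end{lem}

\begin{proof}
We may assume that $x\ne0$. Let $x_1,\dots,x_M$ be the distinct points of its cycle; they all have valuation $v(x)$. They are zeros of the series $(h^M(w)-w)/w\in\calO_v[[w]]$, whose constant term is $\lambda^M-1$. If a series $\sum a_nw^n\in\calO_v[[w]]$ vanishes at $x_i$, its quotient by $w-x_i$ has coefficients $\sum_{n>j}a_nx_i^{n-1-j}\in\calO_v$. Dividing out the $M$ zeros in turn, we find that
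\[
v(\lambda^M-1)\ge M\theta.
\]
If $\lambda^M\ne1$, this gives
\[
M\theta\log Nv\le[K:\bbQ]\hgt(\lambda^M-1)\le[K:\bbQ]\,(M\hgt(\lambda)+\log2),
\]
contrary to the choice of $v$. Thus $\lambda$ is a root of unity, of order $q=q(\lambda)$, and $h^q\in w+w^2\calO_v[[w]]$. The series $x^{-1}h^q(xw)$ satisfies the hypotheses of Lemma~\ref{lem:identity} with $c=\theta$. Its periodic point $w=1$ is therefore fixed.
\end{proof}

\section{Polynomials}\label{sec:polynomials}

\subsection{Valuations of preperiodic points}
Let $d\ge3$, let $\ell\ge d$ be a prime, and let $\Lambda:=\ell\,\bbZ_{(\ell)}$ be the group of rational numbers whose numerator in lowest terms is divisible by $\ell$. Then $\Lambda\cap\bbZ=\ell\bbZ$. If $e$ is an integer prime to $\ell$ and $\nu\in\bbQ\smallsetminus\Lambda$, then $e\nu\notin\Lambda$.

Consider a polynomial
\[
f(z)=a(z-r_1)\cdots(z-r_d)\in K[z],\qquad r_1=0,\quad r_2,\dots,r_d\in\Kbar^*,
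\]
and put $\lambda=f'(0)$. In this subsection $v$ is a finite place such that
\begin{equation}\label{eq:hypothesis}
v(a),\ v(r_2),\ \dots,\ v(r_d)\in\Lambda.
\end{equation}
Number the roots so that $v(r_2)\ge\dots\ge v(r_d)$. Define
\[
\Delta_v:=\begin{cases}\{x\in K:v(x)>v(r_2)\}&\text{if }v(\lambda)=0,\\ \{0\}&\text{otherwise.}\end{cases}
\]
If $v(\lambda)=0$, then
\begin{equation}\label{eq:rescale}
r_2^{-1}f(r_2w)=\lambda w\prod_{j\ge2}\Big(1-\frac{r_2}{r_j}w\Big)\in\lambda w+w^2\calO_v[w].
\end{equation}
So in both cases $f$ maps $\Delta_v$ injectively into itself. In particular, every preperiodic point in $\Delta_v$ is periodic.

\begin{lem}\label{lem:axis}
If $x\in f(K)$ is preperiodic, then $x\in\Delta_v$ or $v(x)\in\Lambda$.
\end{lem}

\begin{proof}
The function
\[
T(\nu):=v(a)+\sum_{j=1}^d\min\{\nu,v(r_j)\}
\]
is strictly increasing on $\bbQ$, because $v(r_1)=\infty$. For $y\in K^*$ we have $v(f(y))\ge T(v(y))$, with equality unless $v(y)$ is one of the $v(r_j)$. By \eqref{eq:hypothesis}, equality holds whenever $v(y)\notin\Lambda$. Moreover
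\[
T(\nu)\in e(\nu)\nu+\Lambda,\qquad\text{where }e(\nu):=\#\{j:v(r_j)>\nu\}\in\{1,\dots,d\}.
\]

We claim that if $y\in f(K)$ is nonzero and preperiodic, and $\nu:=v(y)\notin\Lambda$, then $T(\nu)\notin\Lambda$. This is clear unless $e(\nu)=d=\ell$, so it is enough to rule out that case. In that case $\nu<v(r_d)$ and $T(\nu)=d\nu+v(a)$. Since $(d-1)\nu\notin\Lambda$, we have $T(\nu)\ne\nu$. If $T(\nu)<\nu$, then the valuations $v(f^n(y))=T^n(\nu)$ decrease strictly, which is impossible for a preperiodic point. If $T(\nu)>\nu$, write $y=f(y')$ with $y'\in K^*$. Then $T(v(y'))\le\nu<T(\nu)$, so $v(y')<\nu<v(r_d)$. It follows that $\nu=\ell\,v(y')+v(a)\in\Lambda$, again a contradiction. This proves the claim.

Now suppose that $x\ne0$ and $\nu:=v(x)\notin\Lambda$. By the claim and induction, $v(f^n(x))=T^n(\nu)\notin\Lambda$ for all $n\ge0$. This sequence is constant or strictly monotone, and it takes finitely many values, so $T(\nu)=\nu$. Hence $(e(\nu)-1)\nu\in\Lambda$. As $e(\nu)-1<\ell$, this forces $e(\nu)=1$. Thus $\nu>v(r_2)$ and $v(\lambda)=T(\nu)-\nu=0$, which means that $x\in\Delta_v$.
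\end{proof}

\begin{lem}\label{lem:leg}
Let $s\in K^*$ be a root of $f$ such that $v(s-r_j)\in\Lambda$ whenever $r_j\ne s$. If $x\in f(K)$ is preperiodic and its preperiod is not $1$, then $v(x-s)\in\Lambda$.
\end{lem}

\begin{proof}
If $x\in\Delta_v$, then $v(x-s)=v(s)\in\Lambda$. So assume that $x\notin\Delta_v$. If $f(x)$ were in $\Delta_v$, it would be periodic; then $x$ would be periodic by hypothesis, and would lie in $\Delta_v$ with the rest of its cycle. Thus $f(x)\notin\Delta_v$. By Lemma~\ref{lem:axis}, both $v(x)$ and $v(f(x))$ lie in $\Lambda$; in particular $x\ne s$.

Suppose that $\mu:=v(x-s)\notin\Lambda$. Then $v(x-r_j)=\min\{\mu,v(s-r_j)\}$ for each $j$, and this number either equals $\mu$ or lies in $\Lambda$. Let $e$ be the number of indices for which it equals $\mu$. The root $s$ shows that $e\ge1$, and the root $0$ shows that $e\le d-1$. But then $v(f(x))\in e\mu+\Lambda$ does not lie in $\Lambda$, a contradiction.
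\end{proof}

Let $P(f)$ be the set of preperiodic points in $f(K)$ whose preperiod is $0$ or at least $3$. If $x\in P(f)$, then neither $x$ nor $f(x)$ has preperiod $1$. If $y\in K$ is preperiodic, then $f^3(y)\in P(f)$ when $y$ has preperiod at most $3$, and $f(y)\in P(f)$ otherwise. Counting $\infty$ as well, we obtain
\begin{equation}\label{eq:count}
\#G(f,K)\le1+(d^3+d)\,\#P(f).
\end{equation}

\subsection{Proofs of Theorems~\ref{thm:main} and \ref{thm:cubic}}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Take $d=\ell=3$. At each $v\notin S$, condition \eqref{eq:hypothesis} holds and Lemma~\ref{lem:leg} applies to both of the roots $r$ and $s$. Put $u(z):=(z-r)/(s-r)$, so that $u(z)-1=(z-s)/(s-r)$. Let $W$ be the set of Section~\ref{sec:curves} for $m=3$ and $\Sigma=\{0,1,\infty\}$. This set does not depend on $f$, and $\chi=0$. By Lemma~\ref{lem:leg}, each $x\in P(f)$ satisfies
\[
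u(x)\in W\qquad\text{and}\qquad F(u(x))=u(f(x))\in W,
\]
where $F:=u\circ f\circ u^{-1}$. The cubic polynomial $F$ is not exceptional, since at $z=\infty$ the two sides of \eqref{eq:exceptional} are $3$ and $9$. Proposition~\ref{prop:descent}(b) bounds $\#P(f)$ in terms of $K$ and $S$, and \eqref{eq:count} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (a), apply Theorem~\ref{thm:cubic} with $a=t^3$, $r=\alpha^3$, $s=-\beta^3$, and with $S$ the set of places above $3$; here $r-s=9$.

For (b), let $E$ be the projective cubic $\alpha^3+\beta^3=9$, with its rational point at infinity as origin. It has good reduction at $5$ and six points over $\bbF_5$, so the order of its rational torsion subgroup divides $6$. Its points of order $2$ have $\alpha=\beta$, and its points of order $3$ are the other points at infinity and those with $\alpha\beta=0$. None of these is rational. Hence $(1,2)$ has infinite order, and $V(\bbQ)$ is Zariski dense.

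For (c), a cubic polynomial has at most two finite critical values. If it has three distinct finite fixed points, then one of them has three distinct preimages. Moving that fixed point to $0$ puts the polynomial in the form $az(z-r)(z-s)$ with $rs(r-s)\ne0$. After a scaling, $r-s=9$, and it remains to extract cube roots of $a$, $r$ and $-s$.
\end{proof}

\begin{rem}\label{rem:local}
Let $f(z)=t^3z(z-1)(z+8)$, and let $k$ be $\bbR$ or $\bbQ_p$. Fix a closed disc $D\subset k$ whose interior contains the three roots. If $|t|$ is large, the three inverse branches of $f$ are contractions of $D$ onto disjoint neighborhoods of the roots. The fixed points of their compositions give cycles of every length in $k$.
\end{rem}

\subsection{Proof of Theorem~\ref{thm:higher}}
In the cubic case, cycles inside $\Delta_v$ did no harm because we did not use $v(x)$ in the descent. In higher degree we do use it, and Lemma~\ref{lem:siegel} disposes of these cycles.

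\begin{prop}\label{prop:higher}
Let $d\ge4$, let $\ell\ge d$ be prime, and let $\lambda\in K^*$. There is a constant $B=B(K,S,d,\ell,\lambda)$ with the following property. Let $f\in K[z]$ have degree $d$, with $f(0)=f(1)=0$ and $f'(0)=\lambda$. Suppose that $v(r),v(r-1)\in\Lambda$ for every root $r\ne0,1$ of $f$ and every $v\notin S$. Then $\#G(f,K)\le B$.
\end{prop}

\begin{proof}
Put $\theta=1/(d-1)$ and $q=q(\lambda)$, and enlarge $S$ to contain $S(\lambda,\theta)$. Let $v\notin S$. Since $v(\lambda)=0$, we have $v(a)=-\sum_{j\ge2}v(r_j)\in\Lambda$, so \eqref{eq:hypothesis} holds.

Suppose that $x\in\Delta_v$ is preperiodic, and hence periodic. The root $r_2$ has degree at most $d-1$ over $K$, so $v(r_2)$ has denominator at most $d-1$, and $v(x/r_2)\ge\theta$. Lemma~\ref{lem:siegel}, applied to \eqref{eq:rescale}, gives $f^q(x)=x$.

Consequently, if $x\in P(f)$ and $f^q(x)\ne x$, then $x\notin\Delta_v$ for all $v\notin S$. Lemmas~\ref{lem:axis} and \ref{lem:leg} show that $x$ and $x-1$ lie in $U(S,\ell)$. For $\Sigma=\{0,1,\infty\}$ and $m=\ell\ge5$ we have $\chi=1-3/\ell>0$, so the corresponding set $W$ is finite. Thus $\#P(f)\le\#W+d^q$, and we conclude by \eqref{eq:count}.
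\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
By Bertrand's postulate there is a prime $\ell$ with $d\le\ell\le2d-3$. Let $Y$ be the affine curve $y^\ell=r(1-r)$, $r\ne0$, and let $V:=\Sym^{d-2}Y$. To the point of $V$ given by $(\rho_1,y_1),\dots,(\rho_{d-2},y_{d-2})\in Y$ we attach
\[
f(z)=\lambda z(1-z)\prod_{j=1}^{d-2}\Big(1-\frac z{\rho_j}\Big).
\]
Property (c) follows on moving the fixed point to $0$ and another of its preimages to $1$.

The smooth projective model of $Y$ has a rational point, and its genus is $g_Y=(\ell-1)/2\le d-2$. Hence $V$ is birational to $J\times\bbP^{d-2-g_Y}$, where $J$ is the Jacobian. Every abelian variety over a number field has Zariski dense rational points over some finite extension (see \cite{hassett/tschinkel}), and this gives (b).

For (a), consider a point of $V(K)$ and a finite place $v$ of $K$. Each $(\rho_j,y_j)$ has degree at most $d-2<\ell$ over $K$. If $\rho_j\ne1$, the denominator of $v(y_j)$ is therefore prime to $\ell$, and
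\[
v(\rho_j)+v(1-\rho_j)=\ell\,v(y_j)\in\Lambda.
\]
Either one of the two terms on the left is zero, or they are equal. As $\ell$ is odd, both lie in $\Lambda$. Proposition~\ref{prop:higher} now applies with $S=\emptyset$.
\end{proof}

\section{Rational maps}\label{sec:rational}

Let $g$ and $m$ be as in Theorem~\ref{thm:rational}. To prove that theorem we may enlarge $S$, and we may replace $K$ by a finite extension and $S$ by the places above it. We can thus write
\[
g(z)=\frac\kappa z\prod_{j=2}^k(z-\sigma_j)^{e_j},
\]
where $\sigma_2,\dots,\sigma_k\in K^*$ are distinct and the $e_j$ are integers prime to $m$ with sum $0$. Put $\sigma_1=0$. Since $d\ge2$, we have $k\ge3$. The expansions of $g$ at $0$ and $\infty$ are
\begin{equation}\label{eq:expansions}
g(z)=\frac{\kappa_0}{z}\,G_0(z)=\frac\kappa z\,G_\infty(1/z),
\end{equation}
where $\kappa_0\in K^*$ and
\[
G_0(w)=\prod_{j\ge2}(1-w/\sigma_j)^{e_j},\qquad G_\infty(w)=\prod_{j\ge2}(1-\sigma_jw)^{e_j}.
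\]
The multiplier of the cycle $\{0,\infty\}$ of $tg$ is $\lambda:=\kappa/\kappa_0$, whatever the value of $t$. Put $q=q(\lambda)$. We enlarge $S$ so that it contains $S(\lambda,1/2)$, and so that $\kappa$ and all the differences $\sigma_i-\sigma_j$ with $i\ne j$ are units outside $S$.

\subsection{Valuations of preperiodic points}
Fix $t\in U(S,m)$ and $v\notin S$, and set $f=tg$ and $\tau=v(t)$. Then $v(\kappa_0)=0$, and $G_0,G_\infty\in1+w\calO_v[[w]]$. Define
\[
\Omega_v:=\{0,\infty\}\cup\{x\in K^*:v(x)\ne0\text{ and }v(x)\ne\tau\}.
\]

\begin{lem}\label{lem:omega}
The set $\Omega_v$ is mapped into itself by $f$, and every preperiodic point $x\in\Omega_v$ satisfies $f^{2q}(x)=x$.
\end{lem}

\begin{proof}
By \eqref{eq:expansions}, every $x\in K^*$ with $v(x)\ne0$ satisfies
\begin{equation}\label{eq:reflection}
v(f(x))=\tau-v(x).
\end{equation}
This proves the first assertion. By \eqref{eq:expansions} again, $g$ maps each of the residue discs of $0$ and $\infty$ injectively into the other. So $f$ is injective on $\Omega_v$, and a preperiodic point $x\in\Omega_v$ is periodic. We may assume that $x\ne0,\infty$, and we distinguish two cases.

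Suppose first that $v(x)$ does not lie between $0$ and $\tau$. In view of \eqref{eq:reflection}, after replacing $x$ by $f(x)$ if necessary, we have $v(x)>\max\{0,\tau\}$. Choose $b\in\{1,t\}$ with $v(b)=\max\{0,\tau\}$. From \eqref{eq:expansions} we get
\[
\frac1{f(z)}=\frac z{t\kappa_0G_0(z)}\qquad\text{and}\qquad
f^2(z)=\lambda z\,\frac{G_\infty(1/f(z))}{G_0(z)}.
\]
Hence $1/f(bw)\in w\calO_v[[w]]$ and $b^{-1}f^2(bw)\in\lambda w+w^2\calO_v[[w]]$. Since $v(x/b)\ge1$, Lemma~\ref{lem:siegel} gives $f^{2q}(x)=x$.

Suppose next that $v(x)$ lies strictly between $0$ and $\tau$, so that the same is true of $v(f(x))$. By \eqref{eq:expansions},
\[
\frac{f^2(z)}z=\frac{G_0(f(z))}{G_0(z)}=\frac{G_\infty(1/f(z))}{G_\infty(1/z)}.
\]
Choose $\varpi\in\bbC_v$ with $v(\varpi)=1/2$, and substitute $z=x(1+\varpi w)$. If $\tau>0$, then $z$ and $f(z)$ lie in $\varpi^2\calO_v\langle w\rangle$. If $\tau<0$, the same holds for $1/z$ and $1/f(z)$. In both cases $f^2(z)=z(1+\varpi^2R(w))$ for some $R\in\calO_v\langle w\rangle$. In the coordinate $w$, the map $f^2$ is therefore
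\[
w\longmapsto w+\varpi(1+\varpi w)R(w).
\]
Lemma~\ref{lem:identity} applies with $c=1/2$ and gives $f^2(x)=x$.
\end{proof}

\begin{lem}\label{lem:divisible}
If $x\in\bbP^1(K)$ and $f(x)\notin\Omega_v$, then $x\notin\{\sigma_1,\dots,\sigma_k,\infty\}$, and $m$ divides $v(x-\sigma_j)$ for every $j$.
\end{lem}

\begin{proof}
The first assertion holds because $f(x)\ne0,\infty$. By Lemma~\ref{lem:omega} we also have $x\notin\Omega_v$, so both $v(x)$ and $v(f(x))$ lie in $\{0,\tau\}\subset m\bbZ$. If $v(x)\ne0$, then each $v(x-\sigma_j)$ equals $0$ or $v(x)$. If $v(x)=0$, then at most one of the numbers $v(x-\sigma_j)$ is nonzero. For that index we have $j\ge2$ and
\[
e_j\,v(x-\sigma_j)=v(f(x))-\tau\in m\bbZ,
\]
and $e_j$ is prime to $m$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rational}}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Let $\Sigma$, $W$ and $\chi$ be as in Section~\ref{sec:curves}; they do not depend on $t$. Since $k\ge3$ and $m\ge2$, we have $\chi\ge0$.

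Let $t\in U(S,m)$ and $f=tg$. At most $d^2(d^{2q}+1)$ points $x$ have $f^2(x)$ fixed by $f^{2q}$. Let $x\in\bbP^1(K)$ be any other preperiodic point. By Lemma~\ref{lem:omega}, neither $f(x)$ nor $f^2(x)$ lies in $\Omega_v$ for any $v\notin S$. By Lemma~\ref{lem:divisible}, both $x$ and $f(x)$ lie in $W$. Proposition~\ref{prop:descent} bounds the number of such $x$ independently of $t$, unless $f$ is exceptional.

Suppose that $f$ is exceptional, and choose $z$ with $f(z)=\sigma_2$. Then $z\notin\Sigma$, because $f(\Sigma)\subset\{0,\infty\}$. So \eqref{eq:exceptional} gives $\deg_zf=m\ge2$, and $\sigma_2/t$ is a critical value of $g$. This happens for only finitely many $t$, and for each of them $G(tg,K)$ is finite by Northcott's theorem.
\end{proof}

\section{Quadratic maps with a critical $2$-cycle}\label{sec:critical}

We use the simplest case of Sharkovskii's theorem \cite{sharkovskii}: a continuous self-map of a compact interval with a cycle of length greater than $2$ also has a cycle of length $2$. For the second part of Theorem~\ref{thm:critical} we need the following result.

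\begin{thm}[Ji--Xie {\cite[Thm.~1.9]{ji/xie}}]\label{thm:ji/xie}
Let $(f_t)$ be a non-isotrivial family of rational maps of degree at least $2$, parametrized by a curve, and let $t\mapsto a_t\in\bbP^1$ be a morphism, both defined over a number field. For each $D\ge1$ there is a constant $B$ such that, for every parameter $t$ of degree at most $D$ over $\bbQ$, the point $a_t$ has at most $B$ iterated preimages under $f_t$ of degree at most $D$ over $\bbQ$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Conjugating over $K$, we move the periodic critical point to $\infty$ and its image to $0$. Then $f(z)=a/(z^2+bz)$ with $a\ne0$, and after a scaling $b$ is $0$ or $1$. We regard $K$ as a subfield of $\bbR$.

Suppose that $X$ is a real cycle of length greater than $2$. It avoids $0$, $-b$ and $\infty$. A monotone permutation of a finite subset of $\bbR$ has order at most $2$, so $X$ is not contained in an interval on which $f$ is monotone. This rules out $b=0$, since all points of $X$ would then have the sign of $a$.

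Let $b=1$, and put $Q(z)=z^2+z$ and $I=(-1,0)$. We have
\begin{equation}\label{eq:second}
f'(z)=-\frac{a(2z+1)}{Q(z)^2},\qquad f^2(z)=\frac{Q(z)^2}{Q(z)+a},\qquad f^2(z)-z=\frac{z(z^3+z^2-a)}{Q(z)+a}.
\end{equation}

Assume that $a<0$. If $X$ does not meet $I$, then $f$ is negative on $X$, so $X\subset(-\infty,-1)$, where $f$ is monotone. Hence $X$ meets $I$. On $I$ we have $-1/4\le Q<0$, so $f(I)\subset(0,\infty)$ and $f^2(I)\subset(-1/4,0)$. Now $f$ is increasing on $(-1/4,0)$ and on $(0,\infty)$. Thus $f^2$ is an increasing self-map of $(-1/4,0)$, and it fixes the points of $X$ in that interval. This is a contradiction.

Assume that $a>0$. Then $f$ is positive outside $[-1,0]$ and monotone on $(0,\infty)$, so $X\subset I$. Let $x_-$ and $x_+$ be the least and greatest points of $X$. The continuous self-map
\[
z\longmapsto\max\{x_-,\min\{f(z),x_+\}\}
\]
of $[x_-,x_+]$ has $X$ as a cycle, so it has a cycle of length $2$. That cycle contains neither endpoint, as the endpoints lie in $X$. It is therefore a $2$-cycle of $f$ inside $I$. But the roots of $z^3+z^2-a$ are the fixed points of $f$, so \eqref{eq:second} shows that no such cycle exists. This proves (a).

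We turn to (b), with $D=[K:\bbQ]$. If $b=0$, then $f$ is conjugate to $1/z^2$ over $K(a^{1/3})$. Its preperiodic points then correspond to $0$, $\infty$, and roots of unity in a field of degree at most $3D$, so their number is bounded in terms of $D$.

Let $b=1$. By (a) and \eqref{eq:second}, each $K$-rational preperiodic point is an iterated preimage either of $0$ or of one of at most three fixed points $\xi\in K$. For such a fixed point we have $a=\xi^2(\xi+1)$. Apply Theorem~\ref{thm:ji/xie} to the family $a/Q(z)$, $a\ne0$, with marked point $0$, and to the family $\xi^2(\xi+1)/Q(z)$, $\xi\ne0,-1$, with marked point $\xi$. Both are non-isotrivial, since the multiplier $-(2\xi+1)/(\xi+1)$ of the fixed point is not constant. The resulting bounds depend only on $D$.
\end{proof}

\end{document}
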